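\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\TW}{\mathcal{TW}_k}
\newcommand{\Ck}{\mathrm{C}^{k+1}}
\newcommand{\FOk}{\mathrm{FO}^{k+1}}
\newcommand{\Psys}{\mathcal{P}}
\newcommand{\Strat}{\mathcal{S}}
\newcommand{\wit}{\mathrm{wit}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\tup}[1]{\overline{#1}}
\newcommand{\nm}[1]{\mathtt{#1}}

\title{The Cost of Lov\'asz Theorems for Finite-Variable Logics}
\author{Claude}
\date{Autonomous unpublished manuscript}

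\begin{document}
\maketitle

\begin{abstract}
By a theorem of Dvo\v{r}\'ak, two graphs receive the same number of homomorphisms from every graph of treewidth at most $k$ exactly when they are equivalent in the counting logic $\Ck$, that is, when the $k$-dimensional Weisfeiler--Leman algorithm does not distinguish them. That algorithm runs in time $O(n^{k+1}\log n)$ on $n$-vertex graphs. We prove, with no complexity assumption, that it is optimal up to a factor $n^{2+o(1)}$: for every $k\geq 4$, any deterministic random access machine deciding this equivalence needs time $n^{k-1}/(\log n)^{O(1)}$. The previous bound was $n^{\Omega(k)}$. On colored graphs, the new bound holds for every logic between existential-positive $\FOk$ and $\Ck$. We also show, for every $k\geq 3$, that the smallest graph of treewidth at most $k$ whose homomorphism counts distinguish two inequivalent $n$-vertex graphs has $2^{\Theta(n^{k-1})}$ vertices in the worst case. This closes the gap between the known bounds $2^{\Omega(n^{k/2})}$ and $2^{O(n^{k+1})}$.
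\end{abstract}

\noindent\emph{Keywords:} Homomorphism, Treewidth, Counting Logic, Weisfeiler--Leman Algorithm, Lower Bound.

\section{Introduction}
\label{sec:intro}

Write $\hom(F,G)$ for the number of homomorphisms from a graph $F$ to a graph $G$. Lov\'asz \cite{Lov} showed that these numbers, taken over all $F$, determine $G$ up to isomorphism. When $F$ is confined to a smaller class, they determine $G$ up to a coarser relation, which often turns out to be equivalence in some logic. Comer \cite{Com} proved such \emph{Lov\'asz theorems} for positive-existential, graded, and hybrid modal languages, counting either in the natural numbers or in the Boolean semiring.

The model for these results is the Lov\'asz theorem for $\Ck$, first-order logic with counting quantifiers and $k+1$ variables. Let $\TW$ be the class of graphs of treewidth at most $k$, and write $G\equiv_k H$ if $\hom(F,G)=\hom(F,H)$ for all $F\in\TW$. This relation coincides with $\Ck$-equivalence \cite{Dvo,DGR}. It is also indistinguishability by the $k$-dimensional Weisfeiler--Leman (WL) algorithm \cite{CFI}, a basic tool of graph isomorphism testing and the standard measure of the power of graph neural networks \cite{Mor}.

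A Lov\'asz theorem describes an equivalence by infinitely many counts, and so it raises two quantitative questions. The first is how long it takes to decide whether all the counts agree. The WL algorithm does this in time $O(n^{k+1}\log n)$ on $n$-vertex graphs \cite{IL}, by computing a color for every $k$-tuple of vertices. But the input has only $O(n^2)$ bits and the output has one, so a quite different method might be much faster. A recent preprint of OpenAI \cite{OAtime} proves that time $n^{\Omega(k)}$ is necessary for all sufficiently large $k$. A bound of this form leaves room for an algorithm running in time $n^{k/2}$, say.

The second question is how much of the class $\TW$ is needed. Call $F\in\TW$ a \emph{witness} for $G$ and $H$ if $\hom(F,G)\neq\hom(F,H)$. Let $\wit_k(n)$ be the least number such that any two graphs $G\not\equiv_k H$ with at most $n$ vertices have a witness with at most $\wit_k(n)$ vertices. Seppelt \cite{Sep} proved that $\wit_k(n)\leq 2^{O(n^{k+1})}$, and Lichter and Vinall-Smeeth \cite{LV} recently proved that $\wit_k(n)\geq 2^{\Omega(n^{k/2})}$ for $k\geq3$.

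\paragraph{Main Contributions.}
We answer the first question up to an additive $2$ in the exponent, and the second up to a constant factor in the exponent.
\begin{enumerate}
\item For every $k\geq4$ there is a $c$ such that no deterministic random access machine decides $\equiv_k$ in time $O(n^{k-1}/(\log n)^c)$ (Theorem~\ref{thm:time}). No complexity assumption is used, and the graphs are simple and uncolored.
\item For every $k\geq3$, we have $\wit_k(n)=2^{\Theta(n^{k-1})}$ (Theorem~\ref{thm:size}). Both bounds are new.
\item On colored graphs, the bound in (i) also holds when counting is done in the Boolean semiring, and for equivalence in every logic between existential-positive $\FOk$ and $\Ck$ (Corollary~\ref{cor:logics}).
\end{enumerate}

All the lower bounds come from one simulation. In Sections~\ref{sec:parity} and~\ref{sec:programs}, we show that $\equiv_k$ on graphs with about $N$ vertices can evaluate a Horn program whose facts are indexed by $N^{k-1}$ addresses. Section~\ref{sec:size} applies this to a counter. Section~\ref{sec:time} applies it to a program that runs an arbitrary random access machine for nearly as many steps as there are addresses.

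\section{Preliminaries}
\label{sec:prelim}

We fix $k\geq3$ and put $d=k-1$. Constants in asymptotic notation may depend on $k$. Graphs are finite and simple. A \emph{colored graph} also carries unary predicates; it is thus a transition system with one symmetric action. Except in the upper bound of Section~\ref{sec:size}, vector spaces are finite and over $\Ftwo$. We write $\spn{\cdots}$ for linear span.

\paragraph{Treewidth and Logic.}
We use the following known results. Structures are finite, with unary and binary relations, and the treewidth of a structure is that of its underlying graph.

\begin{theorem}[\cite{Dvo,DJR}]
\label{thm:dvorak}
Two structures are $\Ck$-equivalent if and only if every structure of treewidth at most $k$ has equally many homomorphisms to both.
\end{theorem}

\begin{theorem}[\cite{DKV}]
\label{thm:dkv}
Suppose that every structure of treewidth at most $k$ with a homomorphism to $M$ also has one to $M'$. Then there is a non-empty family of partial homomorphisms from $M$ to $M'$, with domains of size at most $k+1$, which is closed under restriction and in which every member with domain of size at most $k$ extends to any further element of $M$.
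\end{theorem}

\begin{fact}
\label{fact:forest}
If $F\in\TW$, then there are a rooted forest on $V(F)$ and sets $P_v\subseteq V(F)$ of size at most $k$ with these properties: $P_v=\emptyset$ for each root $v$; $P_u\subseteq P_v\cup\{v\}$ whenever $u$ is a child of $v$; and every edge of $F$ has the form $uv$ with $u\in P_v$.
\end{fact}

To see this, take a perfect elimination ordering of a chordal supergraph of $F$ with clique number at most $k+1$. Let $P_v$ consist of the later neighbors of $v$, and let the earliest of them be the parent of $v$.

\paragraph{Random Access Machines.}
A \emph{RAM} is a deterministic program with indirect addressing, conditional jumps, and operations from a fixed finite set of polynomial-time functions on the natural numbers that includes the usual arithmetic. Each instruction takes one unit of time. A RAM for a problem about $n$-vertex graphs is given their adjacency matrices, and it may store only numbers of $O(\log n)$ bits.

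\paragraph{Addresses and Moves.}
Our constructions have a parameter $m\geq2$. Let $D=\Ftwo^m$. An \emph{address} is a tuple $x=(x_1,\dots,x_d)\in D^d$, whose entries we call \emph{registers}. A \emph{move} is a pair $(i,\{a,a'\})$, where $i\leq d$ and $a,a'\in D$ differ in exactly one bit. It \emph{links} $x$ and $x'$ if $\{x_i,x'_i\}=\{a,a'\}$ and $x_j=x'_j$ for all $j\neq i$.

\section{Parity Systems}
\label{sec:parity}

We begin with a proof system for linear equations attached to addresses, and we show that homomorphism counts from $\TW$ detect its refutations.

\begin{definition}
A \emph{parity system} $\Psys$ consists of the following data.
\begin{enumerate}
\item A vector space $E$ and a non-empty set of \emph{cells}, which are subspaces of $E$ of dimension $1$ or $2$. Every one-dimensional subspace of a cell is a cell. The non-zero vectors of the cells are called \emph{letters}.
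\item For each letter, a set of moves.
\item A set of \emph{axioms} $(e,x,c)$, where $e$ is a letter, $x$ is an address, and $c\in\Ftwo$.
\end{enumerate}
A \emph{derivation} is a tree with axioms at its leaves, built with two rules.
\begin{description}
\item[(move)] From $(e,x,c)$ infer $(e,x',c)$, if a move of $e$ links $x$ and $x'$.
\item[(sum)] From $(e,x,c)$ and $(e',x,c')$ infer $(e+e',x,c+c')$, if some cell contains $e$ and $e'$.
\end{description}
The \emph{size} of a derivation is its number of leaves. A \emph{refutation} is a derivation of some $(0,x,1)$. We write $\|\Psys\|$ for $2^m$ times the number of cells, plus the number of axioms, plus the total number of moves of all letters.
\end{definition}

We will represent $(e,x,c)$ by an equation with $k$ terms: one for each register, and one for a checksum of the registers. There are $2^{dm}$ addresses, but each term ranges over only $O(2^m)$ possibilities. A bag of $k+1$ vertices has just enough room to hold one equation and replace one of its terms.

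\paragraph{The Checksum.}
Let $B=D\oplus\Ftwo^d$. For $i\leq d$, define an injective linear map $\iota_i:D\to B$ by $\iota_i(a)=(a,|a|\varepsilon_i)$, where $|a|\in\Ftwo$ is the sum of the bits of $a$ and $\varepsilon_i$ is the $i$th unit vector. The \emph{checksum} of an address is $\sigma(x)=\sum_{i\leq d}\iota_i(x_i)$.

\begin{lemma}
\label{lem:checksum}
Let $i\leq d$. If $\sigma(x)=\sigma(x')$, and $x_j$ and $x'_j$ differ in at most one bit for each $j\neq i$, then $x=x'$.
\end{lemma}
\begin{proof}
The $\Ftwo^d$-component gives $|x_j|=|x'_j|$, so $x_j=x'_j$ for $j\neq i$. The $D$-component then gives $x_i=x'_i$.
\end{proof}

With new basis vectors $g,z_1,\dots,z_k$, put
\[
B^+=B\oplus\spn{g},\qquad V=\bigl(B^+\oplus\spn{z_1,\dots,z_k}\bigr)\otimes E,\qquad \omega=z_1+\dots+z_k .
\]
For an address $x$, let $z_i(x)=z_i+\iota_i(x_i)$ for $i\leq d$, and let $z_k(x)=z_k+\sigma(x)$. Then
\begin{equation}
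\label{eq:omega}
z_1(x)+\dots+z_k(x)=\omega .
\end{equation}

\paragraph{The Graphs.}
We define a set of \emph{sites}, each with a subspace $U_s\leq V$. A site of \emph{type} $(i,A,L)$, where $i\leq k$, $A\subseteq B^+$, and $L$ is a cell, is said to lie in \emph{row} $i$, and its subspace is
\[
U_s=\spn{(z_i+a)\otimes e : a\in A,\ e\in L}.
\]
The sites are the following.
\begin{enumerate}
\item A \emph{register site} of type $(i,\{\iota_i(a)\},L)$, for all $i\leq d$, $a\in D$, and cells $L$.
\item A \emph{move site} of type $(i,\{\iota_i(a),\iota_i(a')\},\spn{e})$, for each move $(i,\{a,a'\})$ of each letter $e$.
\item A \emph{checksum site} of type $(k,\{b,g\},L)$, for all $b\in B$ and cells $L$.
\item For each axiom $(e,x,c)$, its own $k$ \emph{axiom sites}. The $i$th has type $(i,\{\iota_i(x_i)\},\spn{e})$ for $i\leq d$, and the $k$th has type $(k,\{\sigma(x),g\},\spn{e})$.
\item An \emph{adder site} for each letter $e$ and each non-zero $v\in B^+$. It lies in no row, and its subspace is $\spn{v\otimes e,\ \hat v\otimes e}$. Here $\hat v$ is the last vector of a fixed ordered basis of $B^+$ that occurs in $v$.
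\end{enumerate}

A vertex of the graph $H$ \emph{over} a site $s$ is a linear map $\alpha:U_s\to\Ftwo$. If $s$ is the $i$th site of an axiom $(e,x,c)$, then a vertex over $s$ also carries bits $u_{ij}$ for $j\in\{1,\dots,k\}\setminus\{i\}$, subject to
\begin{equation}
\label{eq:parity}
\alpha(z_i(x)\otimes e)+\sum_{j\neq i}u_{ij}=
\begin{cases}c&\text{if } i=1,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Vertices over the same site are non-adjacent. Vertices over distinct sites $s,t$ are adjacent if their linear maps agree on $U_s\cap U_t$ and if, in case $s$ and $t$ are the $i$th and $j$th sites of one axiom, $u_{ij}=u_{ji}$. The graph $G$ is defined in the same way, but with right-hand side $0$ throughout \eqref{eq:parity}.

Every $U_s$ has dimension at most $4$. Hence $G$ and $H$ have the same number $n$ of vertices, with $2^m\leq n=O(\|\Psys\|)$. They can be computed in time $n^2(m+\dim E)^{O(1)}$.

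A \emph{placement} of a graph $F$ is a map $\psi$ from $V(F)$ to the sites that sends adjacent vertices to distinct sites. A \emph{lift} of $\psi$ to $G$ or $H$ is a homomorphism sending each $v$ to a vertex over $\psi(v)$.

\begin{lemma}
\label{lem:lifts}
Every placement lifts to $G$. A placement that lifts to $H$ has equally many lifts to $G$ and to $H$. Hence $\hom(F,G)=\hom(F,H)$ if and only if every placement of $F$ lifts to $H$.
\end{lemma}
\begin{proof}
The lifts to $H$ are the solutions of a system of linear equations, and the lifts to $G$ are the solutions of the associated homogeneous system. Every homomorphism to $G$ or $H$ is a lift of exactly one placement.
\end{proof}

\paragraph{From Refutations to Witnesses.}
The adder sites are used in this direction only. They enforce addition in $B^+$, which lets the checksum follow a register as it moves.

\begin{proposition}
\label{prop:complete}
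If $\Psys$ has a refutation, then $G\not\equiv_k H$.
\end{proposition}
\begin{proof}
Suppose that $G\equiv_k H$. Give every site its own color, and give the vertices of $H$ over it the same color. By Lemma~\ref{lem:lifts}, Theorem~\ref{thm:dkv} applies to the complete graph on the sites and to $H$. We obtain a non-empty family $\Strat$, each member of which chooses pairwise adjacent vertices of $H$ over at most $k+1$ sites. The family is closed under restriction, and members with at most $k$ sites extend to any further site.

Say that $\alpha\in\Strat$ \emph{holds} $w\in V$ if $w\in U_s$ for some site $s$ in its domain. By adjacency, the value $\alpha(w)$ does not depend on the choice of $s$. Suppose that $\alpha$ holds $w_1,\dots,w_j$, where $j\leq k$, and that $w_i\in U_{s_i}$ for each $i$. Then some member of $\Strat$ with domain $\{s_1,\dots,s_j\}$ gives the $w_i$ the same values. Indeed, restrict $\alpha$ to a list of $j$ sites holding these vectors, and replace the entries of the list one at a time, each time extending and then restricting. We call this \emph{exchanging} to $s_1,\dots,s_j$.

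We first show that, if $u+v+w=0$ in $B^+$ and $e$ is a letter, then
\begin{equation}
\label{eq:add}
\alpha(u\otimes e)+\alpha(v\otimes e)+\alpha(w\otimes e)=0
\end{equation}
for every $\alpha\in\Strat$ holding these three vectors. This is clear if one of $u,v,w$ is zero. Otherwise, let $t$ be the last basis vector occurring in any of them. It occurs in exactly two, say $u$ and $v$. Since $k\geq3$, we may exchange to the adder sites of $u$, $v$, and $w$. The first two both hold $t\otimes e$, so the left-hand side of \eqref{eq:add} is unchanged when $u,v$ are replaced by $u+t,v+t$. Now \eqref{eq:add} follows by induction on the position of $t$.

Call $(e,x,c)$ \emph{valid} if $\sum_{i\leq k}\alpha(z_i(x)\otimes e)=c$ for every $\alpha\in\Strat$ holding these $k$ vectors. Axioms are valid: exchange to the sites of the axiom and add up the equations \eqref{eq:parity}. The sum rule preserves validity: exchange to the register sites and the checksum site for $x$ and a cell containing $e$ and $e'$, and use linearity at each site.

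For the move rule, let $(e,x,c)$ be valid, let a move of $e$ in register $i$ link $x$ and $x'$, and let $\alpha$ hold all the vectors $z_j(x')\otimes e$. Exchange so that the $i$th is held by the site of this move and the $k$th by the checksum site $(k,\{\sigma(x'),g\},\spn e)$. Then extend to the checksum site $(k,\{\sigma(x),g\},\spn e)$. Now $\alpha$ also holds all the vectors $z_j(x)\otimes e$. We have $z_i(x)+z_i(x')=\sigma(x)+\sigma(x')$, and both checksum sites hold $(z_k+g)\otimes e$. So the sums for $x$ and $x'$ differ by
\[
\alpha\bigl((\sigma(x)+\sigma(x'))\otimes e\bigr)+\alpha\bigl((\sigma(x)+g)\otimes e\bigr)+\alpha\bigl((\sigma(x')+g)\otimes e\bigr),
\]
which is $0$ by \eqref{eq:add}. Hence $(e,x',c)$ is valid. Since no $(0,x,1)$ is valid, there is no refutation.
\end{proof}

\paragraph{From Witnesses to Refutations.}
We next identify the sets of $k$ sites that can carry an equation.

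\begin{definition}
A \emph{wall} is a set $W$ of $k$ sites, of types $(i,A_i,L_i)$ for $i=1,\dots,k$, such that $0\in A_1+\dots+A_k$. We put $L_W=L_1\cap\dots\cap L_k$. If $S$ is a set of at most $k$ sites that is not a wall, we put $L_S=0$.
\end{definition}

Since $g\notin B$, a wall has an address $x$ with $\iota_i(x_i)\in A_i$ for $i\leq d$ and $\sigma(x)\in A_k$. It is unique by Lemma~\ref{lem:checksum}, and we call it the \emph{address of the wall}. For example, the sites of an axiom $(e,x,c)$ form a wall $W$ with address $x$ and $L_W=\spn e$.

\begin{lemma}
\label{lem:span}
If $S$ is a set of at most $k$ sites and $\omega\otimes e\in\sum_{s\in S}U_s$, then $e\in L_S$.
\end{lemma}
\begin{proof}
Assume $e\neq0$. The $z_i$-component of $\omega\otimes e$ is $e$, and only sites in row $i$ contribute to it. So $S$ has exactly one site in each row $i$, of type $(i,A_i,L_i)$ say, and $e\in L_i$. Choose a linear $\varphi:E\to\Ftwo$ with $\varphi(e)=1$. Applying $\mathrm{id}\otimes\varphi$ gives $\omega=\sum_i w_i$ with $w_i\in\spn{z_i+a:a\in A_i}$. The coefficient of $z_i$ in $w_i$ is $1$ and $|A_i|\leq2$, so $w_i=z_i+a_i$ for some $a_i\in A_i$. Thus $\sum_ia_i=0$, and $S$ is a wall.
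\end{proof}

\begin{lemma}
\label{lem:twowalls}
Let $S$ be a set of at most $k+1$ sites. Some cell contains $L_W$ for all walls $W\subseteq S$. Moreover, if $W,W'\subseteq S$ are walls, then the address of $W$ is connected to that of $W'$ by moves of any letter $e\in L_W$.
\end{lemma}
\begin{proof}
The set $S$ contains at most two walls, and the claims are clear unless it contains two, $W$ and $W'$. These differ in a single row, so the cell of any shared site contains $L_W$ and $L_{W'}$. Let $x$ and $x'$ be their addresses. If the walls differ in a row $i\leq d$, then $x=x'$ by Lemma~\ref{lem:checksum}. Suppose that they differ in row $k$. Whenever $x_i\neq x'_i$, their common site in row $i$ is a move site whose cell contains $e$. So $(i,\{x_i,x'_i\})$ is a move of $e$.
\end{proof}

\begin{proposition}
\label{prop:sound}
If $F$ is a witness for $G$ and $H$, then $\Psys$ has a refutation of size at most $|V(F)|$.
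\end{proposition}
\begin{proof}
Let $F\in\TW$, and suppose that there is no refutation of size at most $|V(F)|$. By Lemma~\ref{lem:lifts}, it suffices to lift an arbitrary placement $\psi$ of $F$ to $H$. Take the forest of Fact~\ref{fact:forest}. Put $S_v=\psi(P_v)$ and $S_v^+=S_v\cup\{\psi(v)\}$, and let $n_v$ be the number of vertices in the subtree rooted at $v$.

\emph{Upward pass.} We define subspaces $K_v\leq L_{S_v}\oplus\Ftwo$ not containing $(0,1)$. In particular, $K_v=0$ unless $S_v$ is a wall. We maintain the following property.
\begin{quote}
$(*)$\quad If $S_v$ is a wall with address $x$, then $K_v$ is spanned by a list of non-zero pairs $(e,c)$ such that the triples $(e,x,c)$ have derivations of total size at most $n_v$.
\end{quote}
Given $v$, concatenate the lists of its children. If $S_v^+$ contains all the sites of an axiom $(e,x,c)$, append $(e,c)$. As $k+1<2k$, there is at most one such axiom. Let $K_v^+$ be the span of the resulting list.

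Every entry of the list comes from a wall contained in $S_v^+$. By Lemma~\ref{lem:twowalls}, their letters lie in one cell, and all entries can be derived at the address of any wall in $S_v^+$, with total size at most $n_v$. A non-zero element of $K_v^+$ is the sum of a sublist, so it too has a derivation of size at most $n_v$ at that address. Hence $(0,1)\notin K_v^+$. It follows that $K_v^+$ projects injectively into a cell, so $\dim K_v^+\leq2$. Define
\[
K_v=K_v^+\cap(L_{S_v}\oplus\Ftwo).
\]
If $K_v=K_v^+$, then the list establishes $(*)$. Otherwise $\dim K_v\leq1$, and at most one derivation is needed.

\emph{Downward pass.} A \emph{section} over a set $S$ of sites consists of a linear map $\lambda:V\to\Ftwo$ and pairwise adjacent vertices of $H$, one over each site of $S$, whose linear maps are restrictions of $\lambda$. It \emph{respects} a set $K$ if $\lambda(\omega\otimes e)=c$ for all $(e,c)\in K$. We claim that the vertices of a section over $S_v$ respecting $K_v$ belong to a section over $S_v^+$ respecting $K_v^+$.

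Let $U=\sum_{s\in S_v}U_s$. Since $(0,1)\notin K_v^+$, the assignment $\omega\otimes e\mapsto c$, for $(e,c)\in K_v^+$, is a well-defined linear map on a subspace of $V$. If such a vector $\omega\otimes e$ lies in $U$, then $(e,c)\in K_v$ by Lemma~\ref{lem:span}, and so $\lambda(\omega\otimes e)=c$. Hence some linear $\lambda':V\to\Ftwo$ extends this assignment and agrees with $\lambda$ on $U$.

If the site $t=\psi(v)$ belongs to $S_v$, we are done. Otherwise, we take the restriction of $\lambda'$ to $U_t$ as the linear map of the new vertex. It remains to choose the bits $u_{ij}$ when $t$ is the $i$th site of an axiom $(e,x,c)$. Adjacency prescribes $u_{ij}$ when the $j$th site of that axiom is in $S_v$. If some bit is not prescribed, we use it to satisfy \eqref{eq:parity}. If all are prescribed, then $(e,c)\in K_v^+$. By \eqref{eq:omega}, the sum of the $k$ equations \eqref{eq:parity} is the true equation $\lambda'(\omega\otimes e)=c$, so the $i$th follows from the others. This proves the claim.

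Start with the empty section at each root. At each $v$, apply the claim and pass the restriction to $S_u$ to each child $u$; it respects $K_u\subseteq K_v^+$. Send $v$ to the vertex chosen over $\psi(v)$ at $v$. If $u\in P_v$, then $u$ is an ancestor of $v$ and lies in $P_w$ for every $w\neq u$ on the path between them. So the section at $v$ contains the image of $u$. Edges are therefore preserved, and we have lifted $\psi$.
\end{proof}

\section{Horn Programs}
\label{sec:programs}

The sum rule is reversible, since any two letters of a cell yield the third. We now show that parity systems can nevertheless simulate rules that work in one direction only.

\begin{definition}
A \emph{program} has finitely many \emph{predicates} and \emph{rules} $p\leftarrow q\wedge r$, where $p,q,r$ are predicates and $q=r$ is allowed. Its \emph{length} is the number of predicates and rules. A \emph{fact} is a pair $(p,x)$ of a predicate and an address. Each predicate has at most $2^m$ \emph{initial facts} and at most $d2^m$ moves. One fact $(\gamma,x^*)$ is the \emph{goal}. The predicate $\gamma$ has no moves and is on the right-hand side of no rule.

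The \emph{rank} is the pointwise largest function $\rk$ from facts to $\mathbb{N}\cup\{\infty\}$ such that initial facts have rank $0$, $\rk(p,x)=\rk(p,x')$ whenever a move of $p$ links $x$ and $x'$, and
\[
\rk(p,x)\leq1+\max\{\rk(q,x),\rk(r,x)\}
\]
for every rule $p\leftarrow q\wedge r$. The facts of finite rank are those obtained from initial facts by moves and rules, and we call them \emph{derivable}.
\end{definition}

\begin{lemma}
\label{lem:oneway}
For a program of length $\ell$ whose goal has rank $h$, there is a parity system $\Psys$ with $\dim E\leq2\ell$ and $\|\Psys\|=O(\ell2^m)$ that has a refutation if and only if $h<\infty$. Every refutation has size at least $2^{h-1}$.
\end{lemma}
\begin{proof}
A basis of $E$ consists of the predicates and two new vectors $a,b$ for each rule. For a rule $p\leftarrow q\wedge r$, put $t=q+r$ if $q\neq r$, and $t=q$ otherwise. The rule contributes the cells
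\[
\spn{q,r},\qquad\spn{t,a},\qquad\spn{t,b},\qquad\spn{a,b},\qquad\spn{a+b,p}
\]
and their one-dimensional subspaces. Each predicate also spans a cell. We call the letters $t+a$, $t+b$, and $a+b+p$ \emph{free}.

Predicates keep their moves. A free letter has, in every register, the moves along a spanning tree of the cube $D$. Other letters have no moves. The axioms are $(f,0,0)$ for each free letter $f$, $(p,x,0)$ for each initial fact $(p,x)$, and $(\gamma,x^*,1)$.

Free letters can be derived with value $0$ at every address. From $(q,x,0)$ and $(r,x,0)$ we can therefore derive $t$, then $a$ and $b$, then $a+b$, and then $p$, all at $x$ with value $0$. So if $h<\infty$, we derive $(\gamma,x^*,0)$ and obtain a refutation.

For the remaining claims, define a weight $w_x$ at each address $x$. Give $0$ and the free letters weight $1$. Put $w_x(p)=2^{\rk(p,x)}$ for each predicate, and for each rule put
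\[
w_x(t)=w_x(a)=w_x(b)=\max\{w_x(q),w_x(r)\},\qquad w_x(a+b)=w_x(p).
\]
The weight of a letter is unchanged by its moves. Also, $w_x(e+e')\leq w_x(e)+w_x(e')$ within every cell. For $\spn{a,b}$ this holds because $w_x(p)\leq2w_x(t)$. In every other two-dimensional cell, the largest weight is attained by at least two letters.

Let $\Gamma$ consist of $\gamma$ and the letters $a+b$ of the rules with left-hand side $\gamma$. The two-dimensional cells meeting $\Gamma$ are the cells $\spn{a,b}$ and $\spn{a+b,\gamma}$ of these rules. At $x^*$, every letter of a cell meeting $\Gamma$ has weight at least $2^{h-1}$, except for the free letters $a+b+\gamma$.

We show by induction that a derivation of size less than $2^{h-1}$ is of one of two kinds:
\begin{enumerate}
\item it ends in some $(e,x,0)$ and has size at least $w_x(e)$; or
\item it ends in $(e,x^*,1)$ with $e\in\Gamma$.
\end{enumerate}
This holds for axioms. It is preserved by moves, as letters in $\Gamma$ have none. A sum of two derivations of kind (i) has kind (i), by the inequality above. A sum of two of kind (ii) ends in $0$ or a free letter with value $0$, so it has kind (i). In a sum of one of each kind, the one of kind (i) ends in a vector of weight less than $2^{h-1}$. That vector is $0$ or $a+b+\gamma$, so the sum has kind (ii).

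A refutation is of neither kind, so its size is at least $2^{h-1}$. In particular, there is none if $h=\infty$.
\end{proof}

\noindent Combining this lemma with Propositions~\ref{prop:complete} and~\ref{prop:sound} gives our simulation.

\begin{theorem}
\label{thm:sim}
From a program of length $\ell$, one can compute graphs $G$ and $H$ with $n$ vertices each, where $2^m\leq n=O(\ell2^m)$, in time $n^2(\ell+m)^{O(1)}$, such that
\begin{enumerate}
\item $G\not\equiv_k H$ if and only if the goal is derivable; and
\item if the goal has finite rank $h$, then every witness has at least $2^{h-1}$ vertices.
\end{enumerate}
\end{theorem}

\paragraph{Tests and Steps.}
We use two abbreviations in programs, each of length $O(1)$. For $P\subseteq D$, the \emph{test} $[x_i\in P]$ is a predicate derivable exactly where $x_i\in P$. Its initial facts are at the addresses with $x_i\in P$ and all other registers zero. Its moves follow a spanning tree of $D$ in each of the other registers.

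Let $f$ be a partial injection on $D$ such that $f(a)$ always differs from $a$ in exactly one bit. A \emph{step from $q$ to $p$ along $f$ in register $i$} derives $(p,x')$ from $(q,x)$, where $x'$ is obtained from $x$ by replacing $x_i$ with $f(x_i)$. To implement it, split the domain of $f$ into two parts according to $|a|$. For each part $P$, take a new predicate $u$ with the moves $(i,\{a,f(a)\})$ for $a\in P$, and the rules
\[
u\leftarrow q\wedge[x_i\in P],\qquad p\leftarrow u\wedge[x_i\in f(P)].
\]
The pairs $\{a,f(a)\}$ with $a\in P$ are disjoint, so exactly the intended facts of $p$ are derived.

\section{The Size of Witnesses}
\label{sec:size}

The lower bound on $\wit_k$ needs only a program of constant length that visits every address.

\begin{proposition}
\label{prop:lower}
$\wit_k(n)\geq2^{\Omega(n^{k-1})}$.
\end{proposition}
\begin{proof}
Let $f$ be the successor function of a cyclic Gray code on $D$, and let $a^*=f^{-1}(0)$. We use predicates $p_1,\dots,p_{d+1}$, where $p_i$ means that register $i$ is to be incremented. For each $i\leq d$, there are two steps in register $i$. One goes from $p_i$ to $p_1$ along the restriction of $f$ to $D\setminus\{a^*\}$. The other goes from $p_i$ to $p_{i+1}$ along its restriction to $\{a^*\}$. The fact $(p_1,0)$ is initial, and the goal is $(p_{d+1},0)$.

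This program is an odometer. The derivable facts of the $p_i$ form a sequence without repetitions, in which each fact can be derived only from the preceding one. The sequence contains $(p_1,x)$ for every address $x$ and ends in the goal. So the goal has finite rank at least $2^{dm}$. Theorem~\ref{thm:sim} gives inequivalent graphs with at most $C2^m$ vertices, for a constant $C$, all of whose witnesses have at least $2^{2^{dm}-1}$ vertices. Choose $m$ maximal with $C2^m\leq n$.
\end{proof}

\paragraph{The Upper Bound.}
We use chains of matrix algebras, as has been done for the number of WL rounds \cite{LPS,GLN,DN}, but we apply them to homomorphism counts directly. Fix graphs $G$ and $H$ with at most $n$ vertices, and let $\Omega$ be the disjoint union of $V(G)^k$ and $V(H)^k$.

A \emph{pattern} is a graph $F$ with a tuple $\tup u\in V(F)^k$ of \emph{labeled} vertices, not necessarily distinct, that lie in one bag of a tree decomposition of width at most $k$. Its \emph{cost} is the number of unlabeled vertices. It defines a function on $\Omega$, whose value at $\tup v$ is the number of homomorphisms sending $\tup u$ to $\tup v$. Let $Y(r)\leq\mathbb{C}^\Omega$ be the span of the functions of the patterns of cost at most $r$. For $h_0,\dots,h_k\in\mathbb{C}^\Omega$, put
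\[
J(h_0,\dots,h_k)(\tup v)=h_0(\tup v)\sum_w\prod_{i=1}^kh_i(\tup v[i\mapsto w]),
\]
where $w$ ranges over the graph containing $\tup v$, and $\tup v[i\mapsto w]$ is $\tup v$ with its $i$th entry replaced by $w$. Then
\begin{equation}
\label{eq:glue}
J\bigl(Y(r_0),\dots,Y(r_k)\bigr)\subseteq Y(r_0+\dots+r_k+1).
\end{equation}
Indeed, $J$ glues $k+1$ patterns to a new bag of $k+1$ vertices. Repeated labels merely identify vertices of this bag, and if a loop results, the function is zero.

\begin{lemma}
\label{lem:stable}
If $Y((k+1)r+1)=Y(r)$, then $Y(r)$ contains the function of every pattern.
\end{lemma}
\begin{proof}
We use induction on the cost, the case of cost $0$ being trivial. Let $(F,\tup u)$ have positive cost. Take a rooted tree decomposition of width at most $k$ whose root bag is the set of labeled vertices, and in which every other bag has exactly one vertex not in its parent. Let $w$ be the new vertex of a child of the root.

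Each subtree below this child shares at most $k$ vertices with the child's bag. Those vertices all occur in $\tup u$, or they all occur in some $\tup u[i\mapsto w]$. The same holds for the ends of an edge from $w$ to a labeled vertex. Distribute these subtrees and edges accordingly, and assign the rest of $F-w$ to $\tup u$. This expresses the function of $(F,\tup u)$ as $J(h_0,\dots,h_k)$, where the $h_i$ come from patterns of smaller cost. They lie in $Y(r)$ by induction, and \eqref{eq:glue} completes the proof.
\end{proof}

An algebra $A$ of complex matrices that is closed under conjugate transposition is isomorphic to a direct sum $\bigoplus_iM_{a_i}(\mathbb{C})$. We put $\Phi(A)=\sum_i(2a_i-1)$. All algebras below are of this kind and contain the identity matrix.

\begin{lemma}
\label{lem:bimodule}
Let $A\subseteq A'$ be algebras, and let $\delta=\Phi(A')-\Phi(A)$. Then $\delta\geq0$, and every chain of $A$-bimodules between $A$ and $A'$ has at most $\delta(\delta+1)$ strict inclusions.
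\end{lemma}
\begin{proof}
Let $A$ have simple modules of dimensions $a_1,\dots,a_c$, and let $A'$ have simple modules of dimensions $a'_1,\dots,a'_{c'}$. Let $\mu_{ij}$ be the multiplicity of the $i$th simple $A$-module in the $j$th simple $A'$-module. Then $a'_j=\sum_i\mu_{ij}a_i$, and the matrix $\mu$ has no zero row or column. Put
\[
\beta_j=\sum_i\mu_{ij},\qquad \eta=\sum_j\beta_j-c\geq0,\qquad \eta'=\sum_j\beta_j-c'\geq0 .
\]
We have $\sum_ja'_j-\sum_ia_i=\sum_ia_i(\sum_j\mu_{ij}-1)\geq\eta$. Hence $\delta\geq2\eta+c-c'=\eta+\eta'$.

If $M$ and $N$ are simple $A$-modules, then $M\otimes N^*$ is a simple $A$-bimodule. So $A'$ has composition length $\sum_j\beta_j^2$ as an $A$-bimodule, while $A$ has length $c$. The difference is
\[
\sum_j\beta_j(\beta_j-1)+\eta\leq\eta'(\eta'+1)+\eta\leq\delta(\delta+1).\qedhere
\]
\end{proof}

\noindent We can now determine the size of witnesses.

\begin{theorem}
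\label{thm:size}
For every $k\geq3$, we have $\wit_k(n)=2^{\Theta(n^{k-1})}$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:lower}, it suffices to show that $\wit_k(n)\leq(4k+12)^{4n^{k-1}}$. View $h\in\mathbb{C}^\Omega$ as a block-diagonal matrix with one block for each $(v_1,\dots,v_{k-2})$, whose rows and columns are indexed by $v_{k-1}$ and $v_k$. These matrices have order at most $2n^{k-1}$, so $\Phi(A)\leq4n^{k-1}$ for every algebra $A$ of them.

Each $Y(r)$ contains the identity matrix and the constant function $1$. It is closed under conjugate transposition, since we may swap the last two labels. The matrix product $hh'$ equals $J(1,\dots,1,h',h)$, so $Y(r)Y(r')\subseteq Y(r+r'+1)$. Thus the quantity $r+1$ adds under products.

We construct algebras $A$ and numbers $r$ with
\[
A\subseteq Y(r)\qquad\text{and}\qquad r+1\leq(4k+12)^{\Phi(A)-1},
\]
starting from the scalar matrices and $r=0$. Given $A$ and $r$, put $R=(k+1)r+1$, and let $A'\supseteq A$ be the algebra generated by $Y(R)$.

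Suppose that $A'\neq A$. By Lemma~\ref{lem:bimodule}, $\delta=\Phi(A')-\Phi(A)\geq1$. Let $Q$ be the span of $A\,Y(R)\,A$, so that $Q\subseteq Y((k+3)(r+1)-1)$. The bimodules $A\subseteq Q\subseteq Q^2\subseteq\cdots$ increase strictly until they reach $A'$. Hence $A'=Q^j$ for some $j\leq\delta(\delta+1)\leq4^\delta$. So $A'\subseteq Y(r')$, where
\[
r'+1=4^\delta(k+3)(r+1)\leq(4k+12)^\delta(r+1),
\]
and we continue with $A'$ and $r'$.

Eventually $A'=A$. Then $Y(R)\subseteq A\subseteq Y(r)$, so $Y(r)$ contains the functions of all patterns, by Lemma~\ref{lem:stable}. Consider the linear functional that sums a function over $V(G)^k$ and subtracts its sum over $V(H)^k$. On the function of a pattern $(F,\tup u)$, its value is $\hom(F,G)-\hom(F,H)$. Any witness becomes a pattern when all labels are put on one vertex. So if $G\not\equiv_kH$, the functional is non-zero on $Y(r)$, and hence on a pattern of cost at most $r$. This is a witness with at most $r+k\leq(4k+12)^{4n^{k-1}}$ vertices.
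\end{proof}

\section{Time Lower Bounds}
\label{sec:time}

We now turn to the time needed to decide $\equiv_k$. Fix a binary coding of RAM programs that allows padding. Let $\Lambda$ be the set of words $y$, of length $s$ say, that code a program which accepts the input $y$ within $2^s$ instructions, without storing a number of more than $s^2$ bits.

\begin{lemma}
\label{lem:diag}
No RAM decides $\Lambda$ in time $o(2^s)$ using numbers of $O(s)$ bits.
\end{lemma}
\begin{proof}
Otherwise, reverse its answers, and pad the code of the resulting program to a sufficiently long word $y$. This program accepts $y$ if and only if $y\in\Lambda$, and also if and only if $y\notin\Lambda$.
\end{proof}

We will reduce $\Lambda$ to programs of length $s^{O(1)}$ whose addresses have only $s+O(\log s)$ bits. There is no room in such an address for both a time and a memory location. We therefore first arrange that every stored word is read at most once, and then route the read requests along disjoint paths.

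\begin{lemma}
\label{lem:readonce}
From a word $y$ of length $s$, one can compute in time $s^{O(1)}$ a multiple $b$ of $d$ with $s<b=s+O(\log s)$, a word $Z_0$, and Boolean circuits $\nm{addr}$ and $\nm{next}$, with the following property. Let $T=2^{b-1}$. The equations
\[
\pi_t=\nm{addr}(Z_t),\qquad Z_{t+1}=\nm{next}(Z_t,Z_{\pi_t\bmod T})
\]
define words $Z_0,\dots,Z_{T-1}$ and pairwise distinct numbers $\pi_0,\dots,\pi_{T-1}<2^b$ with $\pi_t\bmod T\leq t$. The first bit of $Z_{T-1}$ is $1$ if and only if $y\in\Lambda$.
\end{lemma}
\begin{proof}
We simulate the program coded by $y$, keeping its memory in a binary tree of depth $s^2$ indexed by the bits of the memory locations. A node is a \emph{record}, holding either two child pointers or, at a leaf, a number. Untouched subtrees have null pointers. Each word $Z_t$ has a field for one record, and a pointer to that record is the number $t$. The word $Z_t$ also holds $t$, $y$, the pointer to the root, the number of instructions executed, and $s^{O(1)}$ bits of working space.

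To access a location, the simulation fetches the existing records on the path from the root to its leaf. It fetches one record at each time $t$, by taking its pointer as $\pi_t$, and keeps copies in the working space. It then writes a new version of the whole path from the leaf upward, again one record at a time. It does this even if the access is only a read. The old records on the path are now unreachable from the root, so no record is fetched twice. When nothing is to be fetched, it puts $\pi_t=T+t$.

The simulation first writes $y$ into memory, and then spends $O(s^2)$ time units on each instruction. When the program halts or exceeds a bound in the definition of $\Lambda$, or if $y$ codes no program, it records the answer and idles. So some $T=O(s^22^s)$ suffices. The maps $\nm{addr}$ and $\nm{next}$ are computable in time $s^{O(1)}$, and hence by circuits that can be built in that time.
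\end{proof}

\paragraph{Networks.}
Put $m=b/d$, and identify addresses with $b$-bit numbers. We write $\oplus$ for bitwise addition.

A \emph{network} has finitely many \emph{names} $v$, and a \emph{variable} $v(x)$ for each name and address. The values of the variables are words of a fixed length. An \emph{instruction} consists of at most two source names, a target name, a constant $\delta\in\{0,1\}^b$, and a circuit. At every address $x$ where the source variables have values, the circuit is applied to $x$ and these values. It outputs a flag and a word. If the flag is $1$, the word is assigned to the target variable at $x\oplus\delta$. The network is \emph{consistent} if the least set of assignments closed under its instructions gives each variable at most one value.

\begin{lemma}
\label{lem:network}
A consistent network with a description of size $s^{O(1)}$ can be turned, in time $2^ms^{O(1)}$, into predicates, rules, moves, and initial facts of a program of length $s^{O(1)}$ with the following property. For each name $v$, position $j$, and bit $\beta$, some predicate is derivable at $x$ exactly when $v(x)$ has a value whose $j$th bit is $\beta$.
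\end{lemma}
\begin{proof}
Besides these predicates, take two for each gate of each circuit, one for each truth value. Constants and the bits of $x$ are supplied by tests. We may assume that gates have two inputs, and we write one rule for each line of a gate's truth table. For each name $v$, take a predicate saying that $v(x)$ has a value, derived from either predicate for its first bit.

For each instruction, position $j$, and bit $\beta$, form the conjunction saying that the sources have values, that the flag is $1$, and that the $j$th output bit is $\beta$. Carry it from $x$ to $x\oplus\delta$ by at most $b$ steps, each flipping one bit, and there derive the corresponding predicate of the target.

By consistency, the assignments of the network fix one truth value for each gate, if we read unassigned variables as zero. By induction on rank, every derivable fact is then correct. Conversely, by induction on the order in which assignments are generated, all bits of every assigned value are derivable.
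\end{proof}

\paragraph{Routes.}
We regard each time $t<T$ as a \emph{request}, which must travel from the address $t$ to the address $\pi_t$. For $0\leq i\leq b$, its \emph{$i$-block} is $\lfloor\pi_t/2^i\rfloor$. Let $r_i(t)$ be the number of earlier requests with the same $i$-block. Since the $\pi_t$ are distinct, $r_i(t)<2^i$. Put
\[
X_i(t)=2^i\lfloor\pi_t/2^i\rfloor+r_i(t).
\]
Each $X_i$ is injective, $X_b(t)=t$, and $X_0(t)=\pi_t$. For $0\leq j<i$, let $X_{i,j}(t)$ be $X_i(t)$ with its lowest $j$ bits replaced by those of $X_{i-1}(t)$. Let $\beta_i(t)$ be the parity of the $(i-1)$-block of $t$.

We use names $\nm{req}_i$ and $\nm{hop}_{i,j,\beta}$. The \emph{route} of $t$ visits, for $i=b,b-1,\dots,1$ in turn, the variables
\[
\nm{req}_i(X_i(t)),\quad \nm{hop}_{i,0,\beta_i(t)}(X_{i,0}(t)),\quad\dots,\quad\nm{hop}_{i,i-1,\beta_i(t)}(X_{i,i-1}(t)),
\]
and it ends at $\nm{req}_0(\pi_t)$. Consecutive addresses on a route differ in at most one bit.

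\begin{lemma}
\label{lem:routes}
The routes of distinct requests share no variable.
\end{lemma}
\begin{proof}
They share no variable named $\nm{req}_i$, as $X_i$ is injective. Suppose that $t<t'$, $\beta_i(t)=\beta_i(t')$, and $X_{i,j}(t)=X_{i,j}(t')$. Then $t$ and $t'$ have the same $i$-block, and hence the same $(i-1)$-block. Since $X_i(t)$ and $X_i(t')$ agree outside their lowest $j$ bits,
\[
0<r_{i-1}(t')-r_{i-1}(t)\leq r_i(t')-r_i(t)<2^j .
\]
So $X_{i-1}(t)$ and $X_{i-1}(t')$ differ in their lowest $j$ bits, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:ram}
From a word $y$ of length $s$, one can compute in time $2^ms^{O(1)}$ a program of length $s^{O(1)}$, with $s/d<m=s/d+O(\log s)$, whose goal is derivable if and only if $y\in\Lambda$.
\end{proposition}
\begin{proof}
We build a network for the sequence of Lemma~\ref{lem:readonce}. We first state the intended values of its variables.
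\begin{itemize}
\item For $t<T$, the variables $\nm{state}(t)$, $\nm{mem}(t)$, and $\nm{mem}(T+t)$ hold $Z_t$.
\item On the route of $t$, the variable named $\nm{req}_i$ holds $(\pi_t,X_b(t),\dots,X_i(t))$. The variables named $\nm{hop}_{i,j,\beta}$ hold this list extended by $X_{i-1}(t)$.
\item Each name used on routes has a \emph{twin}. The twin of each variable on the route of $t$ holds $(\pi_t,X_b(t),\dots,X_0(t))$ together with $Z_{\pi_t\bmod T}$.
\item Let $i\geq1$ and $r<2^i$, and suppose that at least $r$ requests have $i$-block $q$. Then $\nm{count}_i(2^iq+r)$ holds $(n_0,n_1)$, where $n_\beta$ is the number of requests $t$ among the first $r$ of them with $\beta_i(t)=\beta$.
\end{itemize}
By Lemma~\ref{lem:routes}, each variable has at most one intended value. The instructions are as follows.
\begin{enumerate}
\item Assign $Z_0$ to $\nm{state}(0)$, and $(0,0)$ to $\nm{count}_i(x)$ whenever $2^i$ divides $x$.
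\item From $\nm{state}(t)$, assign $\nm{mem}(t)$, $\nm{mem}(T+t)$, and $\nm{req}_b(t)$.
\item From $\nm{req}_i(x)$ and $\nm{count}_i(x)=(n_0,n_1)$, where $i\geq1$, compute $\beta=\beta_i(t)$ and $r_{i-1}(t)=n_\beta$, and hence $X_{i-1}(t)$. Assign the next variable of the route. Unless $2^i$ divides $x+1$, also assign to $\nm{count}_i(x+1)$ the pair with $n_\beta$ increased by one.
\item From a $\nm{hop}$ variable, pass the value to the next variable of the route.
\item From $\nm{req}_0(x)$ and $\nm{mem}(x)$, assign the twin of $\nm{req}_0(x)$. From a twin, pass the value to the twin of the preceding variable of the route, if there is one.
\item From $\nm{state}(t)$ and the twin of $\nm{req}_b(t)$, where $t<T-1$, assign $\nm{state}(t+1)$ using $\nm{next}$.
\end{enumerate}
In each case, the target and its value can be computed in time $s^{O(1)}$ from the source address $x$ and the source values. The target address is $x\oplus\delta$, where $\delta$ has the form $2^j$ or $2^j-1$. We use a separate instruction for each possible target name and each such $\delta$, and let the flag select the right one. The description thus has size $s^{O(1)}$.

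The intended assignments are closed under the instructions, so the network is consistent. By induction on $t$, it assigns $\nm{state}(t)$, all variables on the route of $t$, and their twins. Indeed, $\nm{count}_i(X_i(t))$ is assigned either by (i) or by the preceding request with the same $i$-block, and $\nm{mem}(\pi_t)$ is assigned because $\pi_t\bmod T\leq t$.

Now apply Lemma~\ref{lem:network}. Let $p$ be the predicate saying that the first bit of $\nm{state}$ is $1$. Add a new predicate $\gamma$ with the rule $\gamma\leftarrow p\wedge p$, and take $(\gamma,T-1)$ as the goal.
\end{proof}

\noindent Our main theorem follows.

\begin{theorem}
\label{thm:time}
For every $k\geq4$, there is a constant $c$ such that no RAM decides, in time $O(n^{k-1}/(\log n)^c)$, whether two $n$-vertex graphs $G$ and $H$ satisfy $G\equiv_kH$.
\end{theorem}
\begin{proof}
Given $y$ of length $s$, Proposition~\ref{prop:ram} and Theorem~\ref{thm:sim} produce $n$-vertex graphs such that $G\not\equiv_kH$ if and only if $y\in\Lambda$. For some constant $c_0$ and all large $s$, we have $2^s\leq n^{d}\leq2^ss^{c_0}$. The construction uses numbers of $O(s)$ bits and takes time $2^{2s/d}s^{O(1)}$, which is $o(2^s)$ because $d\geq3$. Put $c=c_0+1$. A RAM as in the statement would decide whether $G\equiv_kH$ in time $O(2^s/s)$, using numbers of $O(s)$ bits. This contradicts Lemma~\ref{lem:diag}.
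\end{proof}

\paragraph{The Boolean Semiring and Other Logics.}
Counting in the Boolean semiring records only whether a homomorphism exists. Call two colored graphs \emph{Boolean $k$-equivalent} if the same structures of treewidth at most $k$ have homomorphisms to them. The colors are part of the input.

\begin{corollary}
\label{cor:logics}
Let $k\geq4$, and let $\sim$ be a relation on colored graphs that is implied by $\Ck$-equivalence and implies Boolean $k$-equivalence. Then the lower bound of Theorem~\ref{thm:time} holds for deciding $\sim$.
\end{corollary}
\begin{proof}
Color the vertices of the graphs in the last proof by their sites. If $y\notin\Lambda$, then every placement of a graph in $\TW$ has equally many lifts to $G$ and $H$, by Lemma~\ref{lem:lifts}. The homomorphisms from a loopless structure are the lifts of those placements of its underlying graph that respect its colors, and a structure with a loop has none. So the colored graphs are $\Ck$-equivalent by Theorem~\ref{thm:dvorak}, and $G\sim H$.

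If $y\in\Lambda$, then some placement $\psi$ of some $F\in\TW$ does not lift to $H$. Colored by $\psi$, the graph $F$ has a homomorphism to $G$ but none to $H$, so $G\not\sim H$. Hence the same reduction applies.
\end{proof}

The existence of a homomorphism from a fixed structure of treewidth at most $k$ is expressible in existential-positive $\FOk$ \cite{KV}. The corollary therefore covers equivalence in every logic between that fragment and $\Ck$, including $\FOk$ itself.

\section{Discussion}
\label{sec:discussion}

Figure~\ref{fig:summary} compares our results with the earlier ones. Theorem~\ref{thm:time} is a statement about the relation $\equiv_k$, so it applies to each of its characterizations. None of them, whether logical, algebraic, or combinatorial, can yield a deterministic algorithm that beats the WL bound by more than a factor $n^{2+o(1)}$.

\begin{figure}[h]
\centering
\renewcommand{\arraystretch}{1.35}
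\begin{tabular}{|l|c|c|}
\hline
\textbf{Bound} & \textbf{Previously} & \textbf{This paper}\\
\hline
Time for $\equiv_k$, lower & $n^{\Omega(k)}$ \cite{OAtime} & $n^{k-1}/(\log n)^{O(1)}$\\
\hline
Time for $\equiv_k$, upper & $O(n^{k+1}\log n)$ \cite{IL} & unchanged\\
\hline
$\wit_k(n)$, lower & $2^{\Omega(n^{k/2})}$ \cite{LV} & $2^{\Omega(n^{k-1})}$\\
\hline
$\wit_k(n)$, upper & $2^{O(n^{k+1})}$ \cite{Sep} & $2^{O(n^{k-1})}$\\
\hline
\end{tabular}
\caption{Bounds for homomorphism counts from $\TW$.}
\label{fig:summary}
\end{figure}

\paragraph{Related work.}
Grohe \cite{Gro} proved that equivalence in finite-variable logics is P-complete, and the gadget of Lemma~\ref{lem:oneway} is a linear-algebraic form of his one-way switches. Berkholz \cite{Ber} used the time hierarchy theorem to obtain an unconditional lower bound, with exponent $(k-3)/12$, for the existential $k$-pebble game. The closest predecessor of Theorem~\ref{thm:time} is \cite{OAtime}, which also treats RAMs and uncolored graphs.

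Encoding parity equations as graphs goes back to Cai, F\"urer, and Immerman \cite{CFI}. Counting lifts in order to dispense with colors, as in Lemma~\ref{lem:lifts}, follows Roberson \cite{Rob}; parity lifts are also used for WL lower bounds in \cite{OAlift}. Grohe, Lichter, Neuen, and Schweitzer \cite{GLNS} introduced the idea of a separator with one vertex in each of $k$ rows that moves through reused gadgets. They used it to show that the WL algorithm can need $\Omega(n^{k/2})$ rounds. Lichter and Vinall-Smeeth \cite{LV} modified that construction to force tree decompositions to branch. In our construction, the checksum row and the adder sites take the place of their periodic identifications.

The matrix algebra in Section~\ref{sec:size} is that of Grohe, Lichter, and Neuen \cite{GLN}, who extended an argument of Lichter, Ponomarenko, and Schweitzer \cite{LPS}. D\"oring and Neuen \cite{DN} removed a logarithmic factor from those results, obtaining $O(n^{k-1})$ rounds. Lemma~\ref{lem:bimodule} serves the same purpose here, and we claim no novelty for that step. The bound on rounds does not directly give Theorem~\ref{thm:size}, since the usual passage from rounds to witnesses loses a factor depending on $n$ in every round.

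The idea that circuits with a data-dependent order of evaluation can simulate random access with polylogarithmic overhead is due to Heath, Kolesnikov, and Ostrovsky \cite{HKO} and Heath \cite{Hea}. Proposition~\ref{prop:ram} is a version of it with the uniformity that Theorem~\ref{thm:sim} requires. Lemma~\ref{lem:routes} is the classical argument for packing on a butterfly network \cite{Lei}.

\paragraph{Future work.}
We have located the time exponent of $\equiv_k$ between $k-1$ and $k+1$, but its exact value remains open. Our diagonalization applies only to deterministic machines, and we do not know whether the bound holds for randomized ones. It would also be interesting to determine the time and the witness size required by the bounded-variable fragments of the hybrid languages studied in \cite{Com}.

\end{document}
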